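\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}\newcommand{\HH}{\mathbb H}\newcommand{\DD}{\mathbb D}
\newcommand{\T}{\mathcal T}\newcommand{\cC}{\mathcal C}\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}\newcommand{\kk}{\mathsf k}\newcommand{\hh}{\mathsf h}
\newcommand{\RR}{\mathsf R}\newcommand{\cc}{\mathsf c}\newcommand{\ee}{\mathbf e}
\newcommand{\Mon}{\mathrm{Mon}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Monodromy of quantum resonances]{Monodromy of the quantum resonances\\ of compact hyperbolic surfaces}
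\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quantum resonances of a compact hyperbolic surface, i.e.\ the spectral zeros of its Selberg zeta function, are multivalued analytic functions on Teichm\"uller space. We show that in genus at least four their monodromy is as large as possible: any $N$ non-zero Laplace eigenvalues can be carried to any $N$ others by analytic continuation along a real path. It follows that the non-zero eigenvalues of almost every surface are algebraically independent. The proof uses the scattering theory of the cusped surfaces at the boundary of moduli space and continues the length of a short geodesic to almost imaginary values.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\mathrm{PSL}_2(\R)$ be a finitely generated discrete torsion-free subgroup and let $\Delta$ be the positive Laplacian of $X=\Gamma\backslash\HH$. The \emph{quantum resonances} of $X$ are the poles of the meromorphic continuation of $(\Delta-\frac14-\zeta^2)^{-1}$. For convex-cocompact quotients of infinite volume, and for all classical groups of rank one, Delarue and Hilgert \cite{DH24} identified the resonances with the scattering poles outside an exceptional set and compared the residues at simple poles. This raises the question which coincidences between resonances are forced by the geometry. More generally, one would like to know all relations between resonances that survive the deformations of $\Gamma$.

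We answer this question for compact $X$ of genus $g\ge4$. Here the resonances are the numbers $\pm\sqrt{\lambda_j-1/4}$, where $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ are the eigenvalues of $\Delta$. Call $X$ \emph{simple} if all eigenvalues are simple. An \emph{arc} is a real-analytic map from $[0,1]$ to the Teichm\"uller space $\T_g$. Along an arc the positive eigenvalues can be listed by analytic functions, which may cross. An arc with simple endpoints therefore induces a permutation of $\N=\{1,2,\dots\}$, and so does a \emph{chain}, i.e.\ a finite concatenation of such arcs. The closed chains based at a simple surface $X$ form the \emph{monodromy group} $\Mon(X)\subset\mathrm{Sym}(\N)$.

The corresponding question for zeta functions of curves over finite fields is well understood. Their monodromy is large \cite{KS99}, they are generically irreducible \cite{Ch97}, and their zeros are generically independent \cite{Ko08}. In spectral theory the model result is the connectedness of the eigenvalues of given parity of the quartic oscillator, predicted by Bender and Wu and proved in \cite{EG09}. Uhlenbeck's genericity theorems \cite{Uh76} need an infinite-dimensional space of metrics and do not apply to $\T_g$. For hyperbolic surfaces, Colbois and Colin de Verdi\`ere \cite{CC88} constructed stable crossings of small eigenvalues, and Wolpert \cite{Wo92} and Judge \cite{Ju02} studied the limits of analytic branches under pinching. We know of no earlier result on the monodromy. Our main result reads as follows (see Theorem~\ref{main}).

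\medskip\noindent
{\bf Theorem.} {\it Let $g\ge4$. Almost every $X\in\T_g$ is simple, and for simple $X$ the group $\Mon(X)$ is $N$-transitive on $\N$ for every $N$.}
\medskip

Thus all non-zero eigenvalues of all surfaces of genus $g$ are values of a single multivalued analytic function. This has the following consequences (see Corollary~\ref{cor}).

\medskip\noindent
{\bf Corollary.} {\it Let $g\ge4$. For almost every $X\in\T_g$ the numbers $\lambda_1,\lambda_2,\dots$ are algebraically independent over the field generated by $\pi$, the lengths of the closed geodesics and their exponentials. Moreover, $\int_Xu_iu_ju_k\neq0$ for all non-constant eigenfunctions $u_i,u_j,u_k$ whose indices are not all equal.}
\medskip

In particular, the ordinates of the zeros on the upper half of the critical line are generically linearly independent over $\mathbb Q$.

To prove the theorem we pinch a geodesic and follow an eigenvalue branch. If the branch ends among the modes of the collar, it can be exchanged with its neighbors at conical crossings, which we construct. The obstacle is that it might instead converge to a cusp form of the limit surface. We therefore have to show that this surface generically has no cusp forms (Proposition~\ref{PS}). This step is a case of the conjecture of Phillips and Sarnak \cite{PS85}. The results of \cite{Wo94,Lu01} on that conjecture assume bounds on multiplicities, and the unconditional result of Hillairet and Judge \cite{HJ18} concerns triangles.

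A cusp form tunnels through a collar of length $\ell$ with an amplitude that is a power of $q=e^{-2\pi^2/\ell}$. For real $\ell$ this effect is hidden by corrections of size $\ell^2$. For almost imaginary $\ell$ the relative sizes are reversed, and $q$ becomes an independent parameter. This passage to the limit is suggested by the iterated Dehn twists of Kerckhoff and Thurston \cite{KT90}.

In genus two the hyperelliptic involution makes the monodromy intransitive. Our proof does not cover genus three. It uses self-adjointness to follow the branches, so it does not treat the resonances of non-compact surfaces, and it produces no explicit surface.

\section{Setup}\label{sec:setup}

\subsection{Cores and collars}

Let $\T_{g,n}$ be the Teichm\"uller space of surfaces of genus $g$ with $n$ cusps. Null sets refer to Lebesgue measure in Fenchel--Nielsen coordinates. We write $\lambda=s(1-s)$ and $e(x)=e^{2\pi ix}$. A cusp has coordinates $(x,y)\in\R/\Z\times[1,\infty)$, and the \emph{core} is the complement of the regions $y>2$.

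A \emph{solution} on a cusped surface is a function with $\Delta u=\lambda u$ whose non-zero Fourier modes decay in every cusp. A \emph{cusp form} is a non-zero solution whose zero modes vanish. If $\lambda\ne0$, an eigenfunction whose non-zero modes vanish in one cusp is zero, because its lift to $\HH$ is invariant under two different horocyclic groups. We refer to this as \emph{unique continuation}.

The \emph{collar} of a geodesic of length $\ell$ is the cylinder $2\le y\le T-2$ with metric
\[
V_\ell(y)(dx^2+dy^2),\qquad V_\ell(y)=\ell^2/\sin^2(\ell y),\qquad T=\pi/\ell .
\]
We put $V_0=y^{-2}$. At the second end of a collar we use the coordinates $(x,T-y)$ and mark all objects by a tilde.

Let $Y$ be a cusped surface, possibly disconnected, with some of its cusps grouped in pairs. Open the cusps of the $e$-th pair to geodesics of length $\ell_e$, keep the other Fenchel--Nielsen coordinates, and glue with a twist $\theta_e$, which rotates $x$ at the first end. Then $(Y,\ell_e,\theta_e)$ are local coordinates on the Teichm\"uller space of the glued surface. That surface consists of the collars, the unpaired cusps, and the core $Z$ of $Y$ with a new metric.

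This metric can be taken to be standard near $\partial Z$ and analytic in $Y$ and in the $\ell_e^2$ near $0$. Indeed, the holonomy is analytic in these variables, and so is the developing map $z\mapsto\frac2\ell\tanh\frac{\ell z}2$ of the collar. Local developing maps are then patched with a partition of unity in the hyperboloid model. The same construction gives analytic families of metrics near every point of $\T_{g,n}$.

\subsection{Eigenvalue branches}

On a cusped surface we restrict the Dirichlet form to functions whose zero modes vanish for $y\ge2$. This defines the pseudo-Laplacian, which has compact resolvent \cite{LP76,CdV83}. Cusp forms are among its eigenfunctions. Along an analytic curve, the Laplacian of a compact surface and the pseudo-Laplacian of a cusped surface have complete systems of analytic eigenfunctions and eigenvalues \cite[Ch.~VII]{Ka}. We call these \emph{branches}.

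\begin{lem}[cf.\ {\cite[\S3]{HJ18}}]\label{dich}
If uncountably many surfaces on an analytic curve in $\T_{g,n}$ have cusp forms, then some branch is a cuspidal eigenvalue for all parameters. Hence either almost no surface in $\T_{g,n}$ has a cusp form, or all do.
\end{lem}

\begin{proof}
Outside a countable set of parameters, each eigenspace belongs to one group of identical branches. So one such group contains cusp forms for uncountably many parameters. This means that the linear map sending an eigenfunction to the derivatives of its zero modes at $y=2$ has a kernel, which is an analytic condition. For the last claim, note that through any point there is a line meeting a given set of positive measure in uncountably many points.
\end{proof}

For compact surfaces the next lemma is due to Wolpert and Judge \cite{Wo92,Ju02}. We give a proof that allows cusps.

\begin{lem}\label{limit}
If one length $\ell$ tends to $0$ and the other coordinates are fixed, every branch $\lambda(\ell)$ has a finite limit.
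\end{lem}

\begin{proof}
Put $\sigma=\ell\cot(\ell y)$ and $\rho^2=\sigma^2+\ell^2$. The metric on $|\sigma|\le\frac13$ is $\rho^{-2}d\sigma^2+\rho^2dx^2$, with area form $d\sigma\,dx$. Outside this region we may take the metric analytic in $\ell^2$. Let $u$ be a normalized eigenfunction branch with modes $u_j(\sigma)$, put $\mu_j=2\pi|j|$, and let a dot denote $-\ell\,d/d\ell$. Integrating over $|\sigma|\le\frac13$, we set
\[
E=\ell^2\lambda,\qquad I_j=\ell^4\mu_j^2\int\rho^{-4}|u_j|^2,\qquad I=\sum_jI_j,\qquad D=E-I.
\]
Then $D\ge\sum_j D_j$, where $D_j=\ell^2\int(\rho^2|u_j'|^2+\mu_j^2\sigma^2\rho^{-4}|u_j|^2)$. The first variation formula gives
\begin{equation}\label{var}
\dot\lambda\le2\ell^{-2}I+C\ell^2\lambda,\qquad \dot E\le-2D+C\ell^2E .
\end{equation}
So $E$ converges to some $\kappa\ge0$.

Fix a cutoff $\chi$ equal to $1$ near $\sigma=0$, and let $I_j^\chi$ be $I_j$ with $\chi^2$ inserted. Then $I-\sum_j I_j^\chi\le C\ell^2E$. Test the equation $-(\rho^2u_j')'+\mu_j^2\rho^{-2}u_j=\lambda u_j$ with $\ell^4\chi^2\rho^{-2}\bar u_j$. Since $(\rho^2(\rho^{-2})')'=O(\rho^{-2})$, we get
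\[
I_j^\chi\le(E+C\ell^2)\int\chi^2\ell^2\rho^{-2}|u_j|^2+C\ell^4\|u_j\|^2 .
\]
By Cauchy--Schwarz, for $j\neq0$,
\begin{equation}\label{Ij}
I_j^\chi\le\big(\min\{\mu_j^2,(E+C\ell^2)^2\mu_j^{-2}\}+C\ell^4\big)\|u_j\|^2 .
\end{equation}
Hence $I\le C(E+\ell^2)^2$ and $\dot\lambda\le C\ell^2(\lambda+1)^2$. If $\kappa=0$, integrating this inequality for $1/(\lambda+1)$ shows that $\lambda$ is bounded, and then that it converges.

Suppose that $\kappa>0$ and put $\eta=E-\kappa$. For small $\ell$ the minimum in \eqref{Ij} is at most $\kappa$, so $D\ge\eta-C\ell^2$. If $\mu_j^2>2\kappa$, the minimum is at most $\frac23\kappa$. For the remaining $j$, we integrate by parts with $\rho^{-4}=(\sigma\rho^{-4})'+4\sigma^2\rho^{-6}$ and obtain $I_j\le C\ell^{-1}D_j$. Thus $E-D\le\frac23\kappa+C\ell^2+CD/\ell$, and so $D\ge c\ell$.

Now \eqref{var} gives $\dot\eta<0$ for small $\ell$, whence $\eta>0$. It also gives $\dot\eta\le-\eta-c\ell/2$, i.e.\ $(\eta/\ell)^{\displaystyle\cdot}\le-c/2$. This forces $\eta<0$ for small $\ell$, a contradiction.
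\end{proof}

\section{Collars of complex length}\label{sec:collar}

\subsection{Non-zero modes}

In a collar or a cusp, the $j$-th mode of an eigenfunction satisfies
\begin{equation}\label{ode}
f''=(\mu_j^2-\lambda V_\ell)f,\qquad\mu_j=2\pi|j| .
\end{equation}
Let $\lambda$ range over a compact set, let $T_0$ be large, and put
\[
\mathcal D=\{\ell\in\C:\Re T>T_0,\ \Im T>-1\},\qquad q=e^{-2\pi T}.
\]

\begin{lem}\label{floq}
For $j\ne0$ and $\ell\in\mathcal D\cup\{0\}$ there are solutions $\kk_j,\hh_j$ of \eqref{ode} near $y=2$, holomorphic in $\ell\in\mathcal D$ and in $\lambda$, with the following properties. We write $\mu=\mu_j$.
\begin{enumerate}
\item The vectors $e^{2\mu}(\kk_j,\kk_j'/\mu)(2)$ and $e^{-2\mu}(\hh_j,\hh_j'/\mu)(2)$ equal $(1,-1)+O(1/\mu)$ and $(1,1)+O(1/\mu)$. They differ from their values at $\ell=0$ by $O(|\ell|)$, uniformly in $j$.
\item For real $\ell>0$ we have $\kk_j(T-y)=q^{|j|}\hh_j(y)$.
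\item For $\ell=0$ we have $\kk_j=\sqrt{2\mu y/\pi}\,K_{s-1/2}(\mu y)$ and
\[
\hh_j=\sqrt{2\pi\mu y}\,I_{s-1/2}(\mu y)-e^{i\pi s}\kk_j .
\]
\end{enumerate}
\end{lem}

\begin{proof}
On the rays $\pm2+e^{-i\pi/4}[0,\infty)$ we have $|V_\ell|\le C|y|^{-2}$ and $|V_\ell-V_0|\le C\min(|\ell|^2,|y|^{-2})$. Define $\kk_j=e^{-\mu y}m(y)$ by the Volterra equation
\[
m(y)=1-\lambda\int_y^{\infty e^{-i\pi/4}}\frac{1-e^{-2\mu(y'-y)}}{2\mu}\,V_\ell(y')m(y')\,dy' ,
\]
and put $\hh_j(y)=\kk_j(e^{-i\pi}y)$. The kernel is bounded by $1/\mu$, which gives (1). For real $\ell$ the function $\kk_j$ is holomorphic in the lower half-plane and is characterized by its asymptotics. Since $V_\ell$ has period $T$, we get $\kk_j(y+T)=e^{-\mu T}\kk_j(y)$, which is (2). Part (3) follows from $K_\nu(e^{-i\pi}z)=e^{i\pi\nu}K_\nu(z)+i\pi I_\nu(z)$.
\end{proof}

We formulate all eigenvalue problems on the core. The unknown is a pair $(u,\psi)\in H^1(Z)\oplus H^{-1/2}(\partial Z)$, whose norm we denote by $\|u\|$. The equation is
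\[
\int_Z(\langle du,d\phi\rangle-\lambda u\phi)\,dA=\int_{\partial Z}\psi\phi\,dx\qquad\text{for all }\phi\in H^1(Z).
\]
On each boundary circle we write the $j$-th mode of $(u,\psi)$ as the Cauchy data of $A_j\kk_j+B_j\hh_j$, and we use the norms
\[
\|A\|^2=\sum_{j\ne0}\mu_je^{-4\mu_j}|A_j|^2,\qquad \|B\|^2=\sum_{j\ne0}\mu_je^{4\mu_j}|B_j|^2 .
\]
At an unpaired cusp the boundary condition is $B=0$. By Lemma~\ref{floq}(2), the condition across a collar is
\begin{equation}\label{glue}
B_j=q^{|j|}\tilde A_j,\qquad\tilde B_j=q^{|j|}A_j\qquad(j\ne0).
\end{equation}

Up to normalization and a compact error, prescribing $B$ means prescribing $\psi+|\partial_x|u$, which is a coercive problem. The coupling in \eqref{glue} is compact and has norm $O(|q|)$. So if we add as many conditions on zero modes as there are boundary circles, we obtain a Fredholm operator of index zero. Apart from those conditions, it is holomorphic in $(\ell,\lambda,q)$, where $q$ may be treated as an independent variable, and it differs from its value at $\ell=0$ by $O(|\ell|)$. We shall often use that, if such operators converge in norm, normalized elements of their kernels have a subsequence converging to a non-zero element of the kernel of the limit.

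\subsection{Zero modes}

Let $f_\pm$ be the solutions of $f''=-\lambda f/\sin^2z$ that are even and odd about $z=\pi/2$. The zero modes at the two ends of a collar match if and only if
\begin{equation}\label{glue0}
u_0\pm\tilde u_0\in\C f_\pm(\ell\,\cdot).
\end{equation}
This condition is holomorphic in $\ell\in\mathcal D$. We need three descriptions of it.

\smallskip\noindent(Z1) Near a value $\lambda=\frac14+r^2$ with $r>0$, take $s$ near $\frac12-ir$. Write $u_0=A_0\phi_{1-s}+B_0\phi_s$ with the Frobenius solutions $\phi_s=y^s(1+O(\ell^2y^2))$. Then \eqref{glue0} reads
\begin{equation}\label{gluew}
B_0\pm\tilde B_0=w\,\varrho_\pm(s)(A_0\pm\tilde A_0),\qquad w=\ell^{2s-1}.
\end{equation}
Here $\varrho_\pm$ is holomorphic and does not depend on $\ell$. For $\Re s=\frac12$ we have $|\varrho_\pm|=1$ and $|w|=e^{-2r\arg T}$.

\smallskip\noindent(Z2) Let $t$ be the distance from the geodesic, so that $\cosh t=1/\sin(\ell y)$. The end $y=2$ lies at $t=L=\log(1/\ell)+o(1)$. The function $v=V_\ell^{1/4}u_0$ satisfies
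\[
v''=\big(\tfrac14-\lambda+\tfrac14\cosh^{-2}t\big)v .
\]
By Gronwall's inequality, transport across the collar has norm at most $\ell^{-C}$. For $\lambda\le\frac14$ the even and odd solutions $v_\pm$ are positive and convex on $t>0$. The Riccati equation gives $v_\pm'/v_\pm\to\sqrt{1/4-\lambda}$, locally uniformly in $\lambda$. So both lines in \eqref{glue0} converge to $\C y^{1-s}$, where $s\ge\frac12$. For fixed $\lambda$ this also holds for $\ell\to0$ in $\mathcal D$, since $f_\pm$ contains the dominant Frobenius solution at $z=0$.

\smallskip\noindent(Z3) For $\lambda=\frac14+r^2$ with $|r|$ small, the exponential decay of the potential gives, after normalization,
\[
(v_\pm,v_\pm')(t)=\big(r^{-1}\sin r(t+\delta_\pm),\ \cos r(t+\delta_\pm)\big)+O(e^{-t}).
\]
The $\delta_\pm$ are analytic in $r^2$. We have $\delta_+(0)\ne\delta_-(0)$, because $v_+$ and $v_-$ are independent.

\subsection{Flux}

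Let $\ell=0$ and $\lambda>0$. By Green's formula, the sum of $\Im(\bar u_j\partial_yu_j)$ over all boundary circles and modes vanishes. Lemma~\ref{floq}(3) gives $\Im\hh_j=-\sin(\pi s)\kk_j$, where $\sin\pi s>0$. Hence the contribution of a mode $j\ne0$, and that of a zero mode when $\lambda>\frac14$, are
\begin{equation}\label{flux}
2\mu_j\big(\Im(\bar A_jB_j)+\sin(\pi s)|B_j|^2\big)\qquad\text{and}\qquad r\big(|A_0|^2-|B_0|^2\big).
\end{equation}

\section{Scattering matrices}\label{sec:scatt}

\begin{lem}\label{phase}
Let $Y$ have one pair of cusps to be glued, and let $\lambda_*>\frac14$.
\begin{enumerate}
\item Put $\ell=q=0$ and $\lambda=\lambda_*$. Impose \eqref{gluew} with an independent parameter $w$, and a condition $B_0=\varepsilon A_0$ with $|\varepsilon|<1$ at each unpaired cusp. The kernel is the space of cusp forms of $Y$ for $|w|<1$, and for all but finitely many $w$ with $|w|=1$.
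\item Suppose that a branch of the glued surfaces tends to $\lambda_*$ as $\ell\to0$, and that it is cuspidal if there are unpaired cusps. Then $\lambda_*$ is a cuspidal eigenvalue of $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
For $|w|<1$, formula \eqref{flux} shows that all zero modes vanish. The dimension of the kernel of a holomorphic Fredholm family is constant outside a discrete set, which proves (1). In (2) the number $w=\ell^{2s(\ell)-1}$ winds infinitely often around the unit circle. Pass to the limit along a sequence on which it takes a fixed non-exceptional value.
\end{proof}

\begin{lem}\label{noconst}
Let $\dim\T_{g,n}>0$ and $\lambda>0$. For each cusp fix a line of zero modes spanned by a real function. Then almost no surface in $\T_{g,n}$ has a non-zero solution with zero modes in these lines.
\end{lem}

\begin{proof}
The surfaces with such a solution are locally the zeros of an analytic determinant. If the claim fails, every surface has one. Pinch a curve. The problem given by \eqref{glue} and \eqref{glue0} then has a kernel for small real $\ell$, and hence for all $\ell\in\mathcal D$ by the analytic Fredholm theorem.

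Take $T=T_1+i\nu$ with $T_1>T_0$ fixed and integers $\nu\to\infty$. Then $\ell\to0$, whereas $q=e^{-2\pi T_1}$ is constant. Along a subsequence we obtain a non-zero $u$ on the core of the limit surface that satisfies \eqref{glue} with this real $q$. If $\lambda\le\frac14$, its zero modes lie in real lines by (Z2) and carry no flux. If $\lambda>\frac14$, they satisfy \eqref{gluew} with $|w|=e^{-\pi r}$, so their total flux is non-negative.

By \eqref{glue}, the terms $\Im(\bar A_jB_j)$ from the two ends cancel. Thus \eqref{flux} gives $B=\tilde B=0$, and then $A=\tilde A=0$. Unique continuation yields $u=0$, a contradiction.
\end{proof}

Now let $Y$ be a surface with two distinguished cusps, called \emph{inner} and \emph{outer}. For a sequence $\alpha=\sum_{j\neq0}\alpha_j\ee_j$, let $u_\alpha$ be the eigenfunction with $B=\alpha$ at the inner cusp, $B=0$ at all other cusps, and all zero modes in $\C y^{1-s}$. It exists and is unique for $s>1$, and it is meromorphic in $s$. Put
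\[
\RR(\alpha,\xi)=\sum_{j\ne0}2\mu_jA_j(u_\alpha)\,\xi_{-j},
\]
with $A_j$ taken at the inner cusp. This form is symmetric by Green's formula. Let $\cc(\alpha)$ be the coefficient of $y^{1-s}$ of $u_\alpha$ at the outer cusp.

Let $k\ge1$, and let $S\subset\{j:0<|j|<k\}$ be a set that contains $|j|$ whenever it contains $j$. If $\RR_S=(\RR(\ee_j,\ee_{j'}))_{j,j'\in S}$ is invertible, there are unique $\hat\ee_\pm\in\ee_{\pm k}+\C^S$ that are $\RR$-orthogonal to $\C^S$. We write $\cc_\pm=\cc(\hat\ee_\pm)$ and $\RR_{+-}=\RR(\hat\ee_+,\hat\ee_-)$, and define $\RR_{++},\RR_{--}$ likewise.

\begin{lem}\label{probe}
Let $n\ge2$ and $\dim\T_{g,n}>0$. For almost every $Y\in\T_{g,n}$ and all $k,S$, none of the functions
\begin{equation}\label{four}
\det\RR_S,\qquad\cc_+,\qquad\RR_{++}\cc_--\RR_{+-}\cc_+,\qquad\RR_{++}\cc_-^2-\RR_{--}\cc_+^2
\end{equation}
vanishes identically in $s$.
\end{lem}

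\begin{proof}
A rotation of $x$ multiplies each function by a phase. After clearing denominators, each is analytic in $Y$ for fixed $s>1$. So it suffices to find, for each function, one pair $(Y,s)$ where it is non-zero. By (Z2), the quantities $\RR$ and $\cc$ at $s>1$ converge under pinching to those of the limit. We may therefore assume that $(g,n)=(0,4)$.

Place the inner cusp at $\infty$, and use the basis $|j|^{-s}\ee_j$. By Lemma~\ref{floq}(3), $u_\alpha$ is a Poincar\'e series formed with $I$-Bessel functions. Its Fourier expansion (\cite{Ni73}, \cite[Ch.~5]{Iw02}) gives, up to non-zero factors depending only on $s$,
\begin{align*}
\RR_{jj'}&=D_j\delta_{j,-j'}+\sum_\gamma c_\gamma^{-2s}\,e(j\gamma\infty+j'\gamma^{-1}\infty)\,\Psi_s(jj'/c_\gamma^2),\\
\cc_j&=\sum_{\gamma'}c_{\gamma'}^{-2s}\,e(j\gamma'\infty),\qquad\qquad\Psi_s(x)=\sum_{\nu\ge0}\frac{(4\pi^2x)^\nu}{\nu!\,(2s)_\nu}.
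\end{align*}
Here $\gamma$ runs over the non-trivial double cosets at the inner cusp, $\gamma'$ runs over those joining the outer cusp to the inner one, and $c_\gamma$ is the lower left entry. The term $D_j=e^{i\pi s}|j|^{1-2s}(2\pi)^{-2s}\Gamma(2s)$ grows faster than any exponential as $s\to+\infty$.

Triangulate $Y$ as a tetrahedron, and give opposite edges equal lambda lengths $l_1,l_2,l_3$ in the sense of \cite{Pe87}. The horocycles have length one when $l_1^2+l_2^2+l_3^2=l_1l_2l_3$. The three edges issuing from $\infty$ have $c$-values $l_i$. We let the first end at $0$, and the second at the lift $\xi=l_3/(l_1l_2)$ of the outer cusp. The parabolic generator at the end of the $i$-th edge has $c=l_i^2$.

The point $(3,3,3)$ is $\Gamma(3)\backslash\HH$. There these three generators and their inverses are the only $\gamma$ with $c_\gamma<18$, and the second edge is the only $\gamma'$ with $c_{\gamma'}<6$. Fix $l_1$ slightly below $3$ and vary $l_3/l_2$ near $1$. Then $l_1<l_2,l_3$, and $\xi$ runs through an interval. Up to errors $O(e^{-\epsilon s})$, the two sums, divided by $l_1^{-4s}$ and $l_2^{-2s}$, are
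\[
H_{jj'}=2\cos\big(2\pi(j-j')/l_1^2\big)\,\Psi_s(jj'/l_1^4)\qquad\text{and}\qquad e(j\xi).
\]

The matrix $H$ does not depend on $\xi$. On a fixed set of $d$ modes, $\Psi_s(jj'/l_1^4)$ is at least $cs^{-d}$ as a quadratic form, by the Vandermonde determinant. The cosine matrix is positive semidefinite with diagonal $2$. By the Schur product theorem, $H\ge cs^{-d}$.

The pairs $\pm j$ contained in $S$ can be eliminated with super-exponentially small errors, because of the terms $D_j$. The remaining elements of $S$ are positive, so $\det\RR_S\ne0$ for large $s$. With the above normalizations and up to exponentially small errors, $\RR_{\pm\pm}$ equals a Schur complement $H_\pm$ of $H$, where $cs^{-d}\le H_\pm\le C$. In the same sense $\cc_\pm$ equals
\[
p_\pm(\xi)=e(\pm k\xi)+\sum_{0<j<k}\omega_j^\pm(s)e(j\xi),
\]
with polynomially bounded $\omega_j^\pm$. Finally, $\RR_{+-}$ is super-exponentially large.

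The coefficient of $e(k\xi)$ in $p_+$ is $1$, and that of $e(-2k\xi)$ in $H_+p_-^2-H_-p_+^2$ is $H_+$. So each of these trigonometric polynomials has modulus at least $cs^{-d}$ at one of any $4k+1$ fixed values of $\xi$. This proves the claim for the second and the fourth function. The third is dominated by $\RR_{+-}\cc_+$.
\end{proof}

\section{Cusp forms at the boundary of moduli space}\label{sec:PS}

We use the theorem of Huxley and Otal \cite{Ot08} that a surface of genus $0$ or $1$ has no cusp form with $\lambda\le\frac14$.

\begin{prop}\label{PS}
For $g\ge2$, almost every surface in $\T_{g,2}$ has no cusp form.
\end{prop}

\begin{proof}
We argue by induction on $g$. By Lemma~\ref{dich} we may assume, for a contradiction, that every surface in $\T_{g,2}$ has a cusp form. We glue $Y\in\T_{1,2}$ and $\tilde Y\in\T_{g-1,2}$ along their inner cusps.

\smallskip\noindent\emph{Step 1: Choice of the pieces.}
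Let $\cE_Y(\ell,\lambda)$ be the following problem on the core of $Y$: $B=0$ at both cusps, the outer zero mode vanishes, and the inner zero mode is free. It has index zero. It is invertible at $\ell=\lambda=0$, since a harmonic function in its kernel has no flux at the inner cusp and is therefore constant. So $\cE_Y(0,\lambda)^{-1}$ is meromorphic. Let $\Sigma(Y)$ be its set of poles.

Let $\mathcal B(Y)$ consist of $\Sigma(Y)$ and of the numbers $\frac14+r^2$, $r>0$, for which one of the functions \eqref{four} has a zero or a pole at $\frac12-ir$. By Lemma~\ref{probe} this set is countable for almost every $Y$. Let $\Sigma_0(Y)$ consist of the cuspidal eigenvalues and of those $\lambda\in(0,\frac14]$ for which $\cE_Y(0,\lambda)$ has a non-zero kernel element with inner zero mode in $\C y^{1-s}$.

By Lemma~\ref{noconst} and Fubini's theorem we can choose the pieces so that
\begin{equation}\label{generic}
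\Sigma_0(Y)\cap\mathcal B(\tilde Y)=\emptyset=\Sigma_0(\tilde Y)\cap\mathcal B(Y).
\end{equation}
By Huxley--Otal or by induction, we can also arrange that neither piece has a cusp form with $\lambda\le\frac14$. From now on the two pieces play symmetric roles.

\smallskip\noindent\emph{Step 2: The limit of a branch.}
For each twist $\theta$, Lemmas~\ref{dich} and~\ref{limit} give a cuspidal branch $\lambda(\ell)$ with a limit $\lambda_*$. Let $u$ and $\tilde u$ be the restrictions of a cusp form to the two cores. Then
\[
\|\cE_Y(0,\lambda)u\|+\|\cE_{\tilde Y}(0,\lambda)\tilde u\|\le C\ell\,(\|u\|+\|\tilde u\|).
\]
Hence $\lambda_*\in\Sigma(Y)\cup\Sigma(\tilde Y)$, so $\lambda_*>0$. Since poles have finite order,
\begin{equation}\label{rate}
|\lambda(\ell)-\lambda_*|\le C\ell^c .
\end{equation}

Suppose that $\lambda_*\le\frac14$. Normalize the cusp forms and take a limit, which is non-zero on $Y$, say. By (Z2), (Z3) and \eqref{rate}, we have $\lambda_*\in\Sigma_0(Y)$. So $\lambda_*\notin\Sigma(\tilde Y)$, and $\|\tilde u\|\le Cq\|u\|$. The inner zero mode of $u$ is then $O(q\ell^{-C}\|u\|)$. Thus the limit is a cusp form on $Y$, which was excluded.

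Therefore $\lambda_*=\frac14+r^2$ with $r>0$. By Lemma~\ref{phase}(2), $\lambda_*$ is a cuspidal eigenvalue of one of the pieces. There are only countably many possibilities, so we may assume that uncountably many $\theta$ modulo $1$ give the same cuspidal eigenvalue $\lambda_*$ of $Y$. By \eqref{generic}, $\lambda_*\notin\mathcal B(\tilde Y)$.

Let $U$ be the space of cusp forms of $Y$ with eigenvalue $\lambda_*$. Put $m=\dim U$ and $\langle f,f'\rangle=\int_Yff'$. Let $u$ solve the equation on the core of $Y$ with $\ell=0$ and $\lambda$ near $\lambda_*$, and with $B=0$ at the outer cusp. For $f,f'\in U$ of bounded norm, Green's formula gives
\begin{equation}\label{green}
(\lambda-\lambda_*)\big(\langle f,f'\rangle+O(\|u-f\|+|\lambda-\lambda_*|)\big)=-\sum_{j\neq0}2\mu_jB_j(u)A_{-j}(f').
\end{equation}
Here the Wronskians of $\kk_j$ at $\lambda$ and at $\lambda_*$ supply the integrals over the cusps.

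\smallskip\noindent\emph{Step 3: Making $q$ independent of $\ell$.}
Fix one of these $\theta$. For $\varepsilon\in\{0,\frac12\}$, let $\cA^\varepsilon(\ell,\lambda,q,w)$ be the problem given by \eqref{glue} and \eqref{gluew}, with $B_0=0$ at the outer cusp of $Y$ and $B_0=\varepsilon A_0$ at that of $\tilde Y$. A cusp form of the glued surface lies in the kernel of both problems.

Exclude the finitely many exceptional values of $w$ in Lemma~\ref{phase}(1). For the other $w$ with $|w|\le1$, the kernel at $(0,\lambda_*,0,w)$ is $U$. The form $\langle\cdot,\cdot\rangle$ is non-degenerate, so Green's formula shows that $\partial_\lambda\cA^\varepsilon$ maps $U$ isomorphically onto a complement of the range. Let $\Pi$ be this map, composed with a projection onto $U$. It does not depend on $w$. Then $d^\varepsilon=\det(1-(\cA^\varepsilon+\Pi)^{-1}\Pi)$ vanishes exactly where $\cA^\varepsilon$ has a kernel, and locally uniformly in $w$,
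\begin{equation}\label{det}
d^\varepsilon=(\lambda-\lambda_*)^m\big(1+O(\lambda-\lambda_*)\big)+O(|\ell|+|q|).
\end{equation}

Let $\mathcal R(q,w)$ be the resultant of the Weierstrass polynomials in $\lambda$ of $d^0$ and $d^{1/2}$ at $\ell=0$. It is holomorphic for small $q$ and for $w$ in a disc of radius between $e^{-\pi r}$ and $1$. We claim that $\mathcal R\equiv0$.

If not, write $\mathcal R=q^p(c(w)+O(q))$ with $c\not\equiv0$. Choose a non-exceptional $w_*$ with $|w_*|=1$ and $c(w_*e^{-\pi r})\ne0$, and put $\eta=1/(p+1)$. Let $\epsilon\to0$ through values with $\epsilon^{-2ir}=w_*$. Let $\ell$ move on the circle $|\ell|=\epsilon$, with $\arg T$ increasing from $0$ until $|q|=\epsilon^\eta$. At the endpoint $\arg T=\pi/2-o(1)$.

Substitute $q=e^{-2\pi^2/\ell}$ and $w=\ell^{2s-1}$. On the disc $|\lambda-\lambda_*|\le\delta/\log(1/\epsilon)$, the number $w$ stays within $O(\delta)$ of the segment $w_*[e^{-\pi r},1]$. For small fixed $\delta$, \eqref{det} and Rouch\'e's theorem show that $d^0$ has exactly $m$ zeros in this disc, all within $O(\epsilon^{\eta/m})$ of $\lambda_*$. The product of the values of $d^{1/2}$ at these zeros is holomorphic in $\ell$ near our circular path. By \eqref{rate} it vanishes for real $\ell$ near $\epsilon$. Hence it also vanishes at the endpoint.

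So at the endpoint $d^0$ and $d^{1/2}$ have a common zero, at which $w=w_*e^{-\pi r}+o(1)$. Replacing $\ell$ by $0$, with $\lambda,q,w$ fixed, changes both functions by $O(\epsilon)$. The resultant lies in the ideal that they generate, so $|\mathcal R(q,w)|\le C\epsilon$. But $|\mathcal R(q,w)|\ge c\,\epsilon^{\eta p}$, and $\eta p<1$. This proves the claim.

Now put $\ell=w=0$. For every small $q>0$ there is $\lambda=\lambda_*+o(1)$ at which both problems have kernel elements $u^0,u^{1/2}$. Apply Green's formula to this pair. The non-zero modes cancel by \eqref{glue}, and what remains is $A_0(u^0)A_0(u^{1/2})=0$ at the outer cusp of $\tilde Y$. Thus $\cA^0$ has a non-zero kernel element $(u,\tilde u)$ whose zero mode at that cusp vanishes.

\smallskip\noindent\emph{Step 4: The leading order as $q\to0$.}
By unique continuation, $U$ has a finite filtration by the subspaces on which $A_j=0$ for $0<|j|<k$ at the inner cusp. Let $U=\bigoplus_kU_k$ be the associated orthogonal decomposition. The map $f\mapsto A_k(f)\ee_k+A_{-k}(f)\ee_{-k}$ identifies $U_k$ with a space $E_k$ of dimension at most two. The spaces $U_k$ are spanned by real functions. So $\langle\cdot,\cdot\rangle$ induces a non-degenerate form $G_k$ on $E_k$, and a one-dimensional $E_k$ is spanned by a vector with both components non-zero.

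Put $\beta=\|\tilde B\|$. The problem on $\tilde Y$ is invertible near $\lambda_*$, so $\|\tilde u\|\le C\beta$ and $\|B\|\le Cq\beta$. Also $\beta\le Cq\|u\|$. Let $f=\sum_kf_k$ be the projection of $u$ to $U$. Then $\|u-f\|\le C(|\lambda-\lambda_*|\,\|u\|+q\beta)$, and we may normalize $\|f\|=1$. Taking $f'=\bar f$ in \eqref{green} gives $|\lambda-\lambda_*|\le Cq\beta$. Consequently
\[
\tilde B=\big(q^{|j|}A_j(f)\big)_j+O(q^2\beta),\qquad \beta\asymp\max_kq^k\|f_k\| .
\]

Along a sequence $q\to0$, the vector $\tilde B/\beta$ converges to a non-zero $\alpha=\sum_k\alpha^{(k)}$ with $\alpha^{(k)}\in E_k$, and $f$ converges to some $f^*$. Let $\RR$ and $\cc$ be those of $\tilde Y$ at $s=\frac12-ir$. Step 3 gives $\cc(\alpha)=0$. If $f'\in U_i$ corresponds to $\xi\in E_i$, then \eqref{green} and \eqref{glue} give
\begin{equation}\label{lead}
(\lambda-\lambda_*)\big(\langle f^*_i,f'\rangle+o(1)\big)=-q^i\beta\big(\RR(\alpha,\xi)+o(1)\big).
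\end{equation}

Let $k$ be maximal with $f^*_k\ne0$. Then $\beta\ge cq^k$, so $\alpha^{(i)}=0$ for $i>k$. Moreover, $\alpha^{(k)}$ is a multiple of the image of $f_k^*$. The case $i=k$ of \eqref{lead} shows that $\lambda-\lambda_*=O(q^k\beta)$. We conclude from \eqref{lead} that $\alpha\in\bigoplus_{i\le k}E_i$ is a non-zero vector with
\begin{equation}\label{system}
\begin{gathered}
\cc(\alpha)=0,\qquad\RR(\alpha,E_i)=0\quad(i<k),\\
\RR(\alpha,\cdot)|_{E_k}\text{ and }G_k(\alpha^{(k)},\cdot)\text{ linearly dependent.}
\end{gathered}
\end{equation}

\smallskip\noindent\emph{Step 5: Varying the twist.}
Infinitely many $\theta$ give the same $k$. A change of the twist multiplies $A_j(f)$ by $z^j$, where $|z|=1$, and leaves $\RR$ and $\cc$ unchanged. Solvability of \eqref{system} is a Zariski closed condition on the spaces $E_i$ and on the projective class of $G_k$. It therefore holds for all $z\in\C^*$, and also in the limit $z\to\infty$.

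In this limit every one-dimensional $E_i$ becomes $\C\ee_i$, so $\bigoplus_{i<k}E_i=\C^S$ with $S$ as in Lemma~\ref{probe}. None of the four numbers \eqref{four} is zero. In particular, $\alpha=\alpha_+\hat\ee_++\alpha_-\hat\ee_-$.

If $\dim E_k=1$, then $\alpha_-=0$ and hence $\cc_+=0$, a contradiction. If $\dim E_k=2$, then $(\alpha_+,\alpha_-)$ is proportional to $(\cc_-,-\cc_+)$. The class of $G_k$ tends to that of $\xi_{-k}\xi'_{-k}$ if $G_k(\ee_{-k},\ee_{-k})\neq0$. Otherwise, by reality, it is the class of $\xi_k\xi'_{-k}+\xi_{-k}\xi'_k$. In these two cases the last condition in \eqref{system} reads, respectively,
\[
\cc_+(\RR_{++}\cc_--\RR_{+-}\cc_+)=0\qquad\text{and}\qquad\RR_{++}\cc_-^2=\RR_{--}\cc_+^2 .
\]
Both are impossible.
\end{proof}

\section{Monodromy}\label{sec:mon}

\subsection{Crossings}

\begin{lem}\label{stable}
Suppose that an arc from $X$ to $X'$ carries finitely many simple eigenvalues $\lambda_i(X)$ to simple eigenvalues $\lambda_{i'}(X')$. If $X_1,X_1'$ are close enough to $X,X'$, then a nearby arc from $X_1$ to $X_1'$ carries each $\lambda_i(X_1)$ to $\lambda_{i'}(X_1')$.
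\end{lem}

\begin{proof}
The given branches are simple except at finitely many times $t_\nu$. Near $t_\nu$ they differ from all other branches by at least $c|t-t_\nu|^k$, for some $k$. In Fenchel--Nielsen coordinates, add to the arc a small affine function multiplied by $\prod_\nu(t-t_\nu)^{k+1}$, chosen to give the new endpoints. The ordered eigenvalues change by a small multiple of $|t-t_\nu|^{k+1}$. So each new branch has the same $k$-jet at $t_\nu$ as the old one, and has the same index as the old one on both sides of $t_\nu$.
\end{proof}

If one surface is simple, then along every line through it all but countably many surfaces are simple. Thus almost every surface is simple. In that case every path can be approximated by chains. If $\lambda_i<\lambda_{i+1}$ along the path, the approximating chains preserve $\{1,\dots,i\}$.

The next lemma is a version of the sign change criterion of Herzberg and Longuet-Higgins \cite{HL63}.

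\begin{lem}\label{swap}
Assume that almost every surface is simple. Let $\DD\subset\T_g$ be an analytically embedded closed disc on which $\lambda_{m-1}<\lambda_m$ and $\lambda_{m+1}<\lambda_{m+2}$. Suppose that $\lambda_m$ is simple on $\partial\DD$ and that its real eigenline is non-orientable there. Then there are closed chains arbitrarily close to $\DD$, based near $\partial\DD$, that exchange $m$ and $m+1$.
\end{lem}

\begin{proof}
In an analytic orthonormal frame for the sum of the two eigenspaces, the traceless part of $\Delta$ is $\left(\begin{smallmatrix}a&b\\b&-a\end{smallmatrix}\right)$. By hypothesis, $\omega=a+ib$ has odd winding number on $\partial\DD$. After rotating the frame, we may assume that $b$ has only simple zeros on $\partial\DD$. An odd number of these have $a>0$.

Following the analytic branches of the curve $b=0$ through its singular points pairs up the zeros on $\partial\DD$. So some branch joins a zero with $a>0$ to one with $a<0$. Along it the two eigenvalues are their mean plus or minus $a$, so they are exchanged. Close the path along $\partial\DD$ and apply Lemma~\ref{stable}.
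\end{proof}

\subsection{Small eigenvalues}

The following lemma goes back to \cite{SWY80,CC88,Bu90}.

\begin{lem}\label{graph}
Let a multicurve $\cC$ cut the surface into $p$ pieces of areas $a_1,\dots,a_p$. Give its curves the lengths $\epsilon w_e$ with $0<w_e\le1$, and keep the other coordinates in a compact set. For small $\epsilon$ we have $\lambda_p\ge c>0$. Moreover, the span of the first $p$ eigenfunctions can be identified with $\R^p$, continuously in the parameters, so that as $\epsilon\to0$,
\[
\|f\|^2\to\sum_ia_if_i^2,\qquad\epsilon^{-1}\int|df|^2\to\frac1\pi\sum_ew_e(f_{e^+}-f_{e^-})^2
\]
uniformly in the parameters. Here $e^\pm$ are the pieces adjacent to the curve $e$.
\end{lem}

\begin{proof}
The Poincar\'e inequality on the cores and Hardy's inequality on the half-collars bound the $L^2$-distance of $u$ from a piecewise constant function by $C\|du\|$. This gives $\lambda_p\ge c$. Extend $f\in\R^p$ by constants on the cores and linearly in $y$ across the collars. This function has the stated asymptotics. Its projection to the first $p$ eigenfunctions differs from it by $O(\sqrt\epsilon)$ in $H^1$ and has no larger energy. The zero modes of the projection at the ends of the collars are within $O(\sqrt\epsilon)$ of the $f_i$, which gives the matching lower bound for the energy.
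\end{proof}

\subsection{Eigenvalues just above $\frac14$}

Let $g\ge4$. Build a surface of genus $g$ from four-holed spheres $W_1,\dots,W_{g-1}$, each glued to the next, cyclically, along two curves. Split $W_1$ along a curve $e_1$ into pairs of pants $P$ and $P'$, each adjacent to both $W_2$ and $W_{g-1}$. Let $\cC_*$ be the resulting multicurve, which has $g$ complementary pieces.

Let $e_1,e_2,e_3$ be the boundary curves of $P$. They lead to the three different pieces $P',W_2,W_{g-1}$. The complement of $P$ is connected. Pinching these curves gives $P=\Gamma(2)\backslash\HH$ and a surface $Y\in\T_{g-2,3}$. We parametrize the three collars by $L_1,L_2,L_3$ as in (Z2).

\begin{lem}\label{star}
There are an open set of surfaces $Y$ and constants $L_0,r_0,C$ such that the following holds for all twists and all $L_1,L_2,L_3\ge L_0$.
\begin{enumerate}
\item The eigenvalues in $(0,\frac14]$ are $\lambda_1,\dots,\lambda_{g-1}$, and they are simple. The inequality $\lambda_{g-1}<\lambda_g$ persists when the curves of $\cC_*$ are shortened.
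\item If $\frac14+r^2$ is a multiple eigenvalue and $0<r\le r_0$, then each $L_e$ is within $C$ of a positive multiple of $\pi/r$.
\item Fix $m\ge g$ and $(L_2,L_3)$. For all large $L_1$, the plane of constant $L_1$ contains a disc $\DD$ as in Lemma~\ref{swap}, on which $\lambda_1,\dots,\lambda_{m-1}$ are simple. It also contains a path from $(L_2,L_3)$ to $\partial\DD$, on which $\lambda_1,\dots,\lambda_{m+1}$ are simple.
\end{enumerate}
\end{lem}

\begin{proof}
For $N=2,3$ the Eisenstein series of $\Gamma(N)$ at $\infty$ is
\[
N^{-s}(N^{2s}-1)^{-1}\big(N^sE(Nz,s)-E(z,s)\big),
\]
where $E$ is the modular Eisenstein series with constant term $y^s+\varphi(s)y^{1-s}$. So the scattering matrix $\Phi$ has diagonal entries $N^{1-2s}\varphi(s)(N-1)/(N^{2s}-1)$, equal off-diagonal entries, and row sums $N^{1-2s}\varphi(s)$. It has no pole in $(\frac12,1)$, and $\Phi(\frac12)=-\mathrm{Id}$. Together with Huxley--Otal, this shows that for $0<\lambda\le\frac14$ these two surfaces have no non-zero solution with zero modes in $\C y^{1-s}$. At $\lambda=\frac14$ one sees this by pairing with the $s$-derivatives of the Eisenstein series.

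Take $W_2,\dots,W_{g-1}$ near $\Gamma(3)\backslash\HH$ and all curves of $\cC_*$ short. By (Z2) and Lemma~\ref{graph}, exactly $g-1$ eigenvalues lie in $(0,\frac14]$. Choose the weights of the curves in $Y$ so that those of a spanning path dominate. The graph Laplacian of $Y$ is then close to a Jacobi matrix and has simple spectrum. This gives (1) for large $L_0$.

For $\lambda$ near $\frac14$, impose \eqref{glue} and prescribe the values $v'$ from (Z2) at the six ends. This problem is uniquely solvable and gives $v=Mv'$, where $M$ is symmetric, real for real $\lambda$, and holomorphic in $\lambda$. As $\lambda\to\frac14$ and all $L_e\to\infty$, it converges to $M^P\oplus M^Y$. We have $M^P=-\frac12\Phi'(\frac12)-(\log2)\,\mathrm{Id}$, and its off-diagonal entries all equal $\log2>0$. The three cusps of $Y$ lie in different pieces. By (Z2), $M^Y$ therefore tends to a diagonal matrix as the curves of $\cC_*$ in $Y$ shrink.

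By (Z3), eigenfunctions with $\lambda=\frac14+r^2$ correspond to the kernel of $\mathsf N-M$. Here $\mathsf N$ acts on the even and odd vectors of the $e$-th collar by $v_\pm(L_e)/v_\pm'(L_e)$, and an infinite value stands for the condition $v'=0$. Consider any sequence with $r\to0$ and all $L_e\to\infty$. After passing to a subsequence, the problem converges to $K+\tau$, where
\[
K=\bigoplus_{e=1}^3\frac12\begin{pmatrix}\delta_++\delta_-&\delta_+-\delta_-\\\delta_+-\delta_-&\delta_++\delta_-\end{pmatrix}-M^P\oplus M^Y ,
\]
with $\delta_\pm=\delta_\pm(0)$. The matrix $\tau$ acts at both ends of the $e$-th collar by $\tau_e\in\R\cup\{\infty\}$. If $\tau_e$ is finite, it is the limit of $L_e-j_e\pi/r$ for suitable integers $j_e\ge1$.

Suppose first that $M^Y$ is diagonal. Then
\[
K=K_1\oplus K_2\oplus K_3-(\log2)\,\mathbf 1\mathbf 1^T,
\]
where $\mathbf 1$ is the indicator vector of the ends at $P$. Each $K_e$ is a $2\times2$ matrix with non-zero off-diagonal entry. So it has distinct eigenvalues, and its eigenvectors do not vanish at the end at $P$.

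If $K+\tau$ has corank at least two, it has a kernel vector orthogonal to $\mathbf 1$. Then some $K_e+\tau_e$ is singular, which forces all kernel vectors to be orthogonal to $\mathbf1$. Hence all three $K_e+\tau_e$ are singular, and the corank is exactly two. This happens at eight finite points $\tau$. At these points $K+\tau$ has as many positive eigenvalues as $\bigoplus_e(K_e+\tau_e)$, and both the numbers $0$ and $1$ occur.

At such a point the kernel is a plane $z_1+z_2+z_3=0$, and the three derivatives in $\tau$ restrict to positive multiples of $z_1^2,z_2^2,z_3^2$. These span all quadratic forms on the plane. So the eight points are non-degenerate, and by the implicit function theorem the whole description persists when $M^Y$ is close to diagonal. We choose $Y$ accordingly. Since corank two requires all $\tau_e$ to be finite, (2) follows by compactness.

For (3), write $m=g+2j-2+\iota$ with $j\ge1$ and $\iota\in\{0,1\}$. Put
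\[
(L_1,L_2,L_3)=(jR,\,R+d_2,\,R+d_3),
\]
with $(d_2,d_3)$ in a large compact set and $R\to\infty$. We count eigenvalues with Rouch\'e's theorem. For each $i<j$ there are two near $r=i\pi/(jR)$, where $\tau_2=\tau_3=\infty$, and they are simple. The next six are $\lambda_{g+2j-2},\dots,\lambda_{g+2j+3}$. Writing $\pi/r=R+x$, their values of $x$ converge, in decreasing order, to the roots of
\[
\det(K+\tau)=0,\qquad\tau=(-jx,\ d_2-x,\ d_3-x).
\]
The vectors $v'$ of simple eigenfunctions converge to the corresponding kernel lines.

The limit problem has multiple roots at only finitely many points $(d_2,d_3)$. Take the one at which $K+\tau$ has corank two and $\iota$ positive eigenvalues. The double root is then in the positions $\iota+1$ and $\iota+2$, which correspond to $\lambda_m$ and $\lambda_{m+1}$. By non-degeneracy the crossing is conical, so the kernel line is non-orientable on a small circle around this point. This circle bounds the required disc.

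By the minimax principle, $\lambda_{m+1}\le\frac14+(C_m/L_1)^2$. By (2), the points of our plane where one of $\lambda_g,\dots,\lambda_{m+1}$ is multiple therefore lie in discs of bounded radius. Their centers are at distance at least $c_mR$ from each other and from the axes. So we can reach the disc centered at $(R,R)$ while avoiding the others. Inside it we proceed to $\partial\DD$, avoiding the finitely many multiple points of the limit problem.
\end{proof}

\subsection{The main result}

\begin{thm}\label{main}
Let $g\ge4$. Almost every $X\in\T_g$ is simple. For simple $X$, the group $\Mon(X)$ is $N$-transitive on $\N$ for every $N$.
\end{thm}

\begin{proof}
\emph{Step 1: Labeling the branches.}
Pinching only $e_1$ gives a surface $X_0\in\T_{g-1,2}$. As $Y$, $L_2$, $L_3$ and the twists vary as in Lemma~\ref{star}, $X_0$ fills an open set. By Proposition~\ref{PS} we can choose these parameters so that $X_0$ has no cusp form. We fix them and consider the ray $L_1\to\infty$.

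By Lemma~\ref{limit}, every branch along the ray converges. By Lemma~\ref{phase}(2), its limit is at most $\frac14$. By Lemma~\ref{star}(1) and (2), it is eventually simple, since $L_2$ is fixed and $\pi/r\to\infty$. Hence the branches are pairwise distinct, and all but countably many surfaces on the ray are simple. This proves the first assertion.

Each branch eventually has a constant index. Each index occurs, because every $\lambda_i$ is eventually simple. We use this bijection to label the eigenvalues of a simple surface $X$ on the ray. Any two simple surfaces are joined by an arc, so it suffices to treat this $X$.

\smallskip\noindent\emph{Step 2: All but finitely many eigenvalues.}
Let $m\ge g$. Go far out on the ray, follow the path of Lemma~\ref{star}(3), run through the closed chain of Lemma~\ref{swap}, and return the same way. We obtain an element of $\Mon(X)$ that fixes $1,\dots,m-1$ and exchanges $m$ and $m+1$.

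It follows that for every $m\ge g$, the pointwise stabilizer of $\{1,\dots,m-1\}$ is transitive on $\{m,m+1,\dots\}$. Thus the closure $\overline{\Mon}(X)$, in the topology of pointwise convergence on $\mathrm{Sym}(\N)$, contains all permutations of $\{g,g+1,\dots\}$.

Write $i\sim j$ if $i=j$ or the transposition $(i\,j)$ lies in $\overline{\Mon}(X)$. This is an invariant equivalence relation with a cofinite class. The complement $F\subset\{1,\dots,g-1\}$ of that class is invariant. It therefore determines a set $F(X')$ for every simple $X'$, compatibly with all chains. It remains to show that $F$ is empty.

\smallskip\noindent\emph{Step 3: The small eigenvalues.}
Say that a multicurve $\cC$ with $p$ complementary pieces \emph{confines} $F$ if $F(X')\subset\{1,\dots,p-1\}$ whenever the curves of $\cC$ are short enough on $X'$. By the gap $\lambda_{p-1}<\lambda_p$ in Lemma~\ref{graph}, this property does not depend on the other coordinates. By Lemma~\ref{star}(1), $\cC_*$ confines $F$.

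Suppose that $\cC$ confines $F$ and that two of its pieces $Q,Q'$ share at least two curves. Assume that $Q$ has at least three boundary curves and is not a pair of pants. Let $\cC_0$ be obtained from $\cC$ by removing the shared curves. We claim that $\cC_0$ confines $F$.

Cut a pair of pants off $Q$, so that both resulting pieces are adjacent to $Q'$. These two pieces and $Q'$ form a triangle in the dual graph. Apply Lemma~\ref{graph} to the enlarged multicurve, which has $p+1$ pieces, giving the curves of $\cC_0$ very small weights. Then $\lambda_1,\dots,\lambda_{p-2}$ are much smaller than $\epsilon$. The eigenvalues $\lambda_{p-1},\lambda_p$ and their eigenlines are modeled by the form
\[
w_{12}(f_1-f_2)^2+w_{13}(f_1-f_3)^2+w_{23}(f_2-f_3)^2\qquad\text{on }\R^3/\R .
\]
Here the piece $Q'$ has index $3$, and $w_{ij}$ is the total weight between two pieces. The three squares span all quadratic forms on this plane. So the model has a conical crossing, at $w_{ij}\propto a_ia_j$, and no other crossing.

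When $w_{13}$ and $w_{23}$ are very small, $F\subset\{1,\dots,p-1\}$ because $\cC$ confines $F$. Move to a small circle around the conical point, keeping $\lambda_{p-1}<\lambda_p$. The inclusion persists. By Lemma~\ref{swap}, a closed chain exchanges $p-1$ and $p$. Since $p\notin F$, we get $p-1\notin F$. The gap $\lambda_{p-2}<\lambda_{p-1}$ persists as the curves of $\cC_0$ shrink, which proves the claim.

Start with $\cC_*$ and $Q=W_2$, and successively merge $W_3,\dots,W_{g-1}$, then $P$, and then $P'$ into $Q$. The hypotheses of the claim hold each time. After the last step $F\subset\{1,\dots,p-2\}$ with $p=2$, so $F=\emptyset$. Hence $\overline{\Mon}(X)$ contains all transpositions, and the theorem follows.
\end{proof}

\begin{cor}\label{cor}
Let $g\ge4$.
\begin{enumerate}
\item A real-analytic function on $\T_g\times(0,\infty)$ that vanishes on the graph of one $\lambda_j$, $j\geq1$, over a non-empty open set vanishes on the graphs of all $\lambda_j$, $j\ge1$.
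\item Let $\mathcal K$ be a countable ring of real-analytic functions on $\T_g$. For almost every $X$, the numbers $\lambda_1(X),\lambda_2(X),\dots$ are algebraically independent over the field generated by the values $f(X)$, $f\in\mathcal K$.
\item For almost every $X$ and all $i,j,k\ge1$ that are not all equal, the eigenfunctions satisfy $\int_Xu_iu_ju_k\ne0$.
\end{enumerate}
\end{cor}

\begin{proof}
Each assertion concerns an expression in $X$ and finitely many eigenvalues or eigenfunctions that is analytic along branches. If such an expression vanishes on a set of positive measure, it vanishes near some simple surface. By Lemma~\ref{stable}, this property is transported along every chain. By Theorem~\ref{main}, the expression then vanishes on every simple surface, for every choice of distinct indices. This proves (1).

In (2) there are countably many non-zero polynomials over $\mathcal K$ to consider. A polynomial that vanishes on all tuples of distinct elements of an infinite set is zero. So a relation holding on a set of positive measure would have coefficients that vanish on all simple surfaces, and hence identically.

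In (3), vanishing of all $\int u_i^2u_j$ with $i\ne j$ would give $u_1^2\in\mathrm{span}(1,u_1)$, which is impossible. Vanishing for all distinct triples would give $u_1u_j\in\mathrm{span}(1,u_1,u_j)$ for every $j>1$. All eigenfunctions would then be constant on almost every level curve of $u_1$. But eigenfunctions separate points.
\end{proof}

\end{document}
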